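\documentclass[12pt]{article}

\usepackage{amssymb,latexsym,amsfonts,amsmath,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem{clm}{Claim}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\M{\mathcal{M}}
\def\eps{\varepsilon}
\def\row{\mathrm{row}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The failure of Kashin's theorem in noncommutative $L_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent By Kashin's theorem, Khinchin's inequality in $L_1$ is satisfied by $n$ orthonormal
functions that live on only $O(n)$ points. We show that no such system satisfies the
noncommutative Khinchin inequality, with a constant independent of $n$, in the $L_1$ spaces of all
tracial von Neumann algebras. For random signs the inequality fails by a power of $n$, even on
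$n^{1+c}$ points.

\vspace{2mm}
\noindent The counterexamples come from a new trace, given by a convergent sum over planar graphs.
Consequently, a Kashin theorem with matrix coefficients can hold only if these traces violate the
Connes embedding property.
\end{abstract}

\section{Introduction}

Let $(\M,\tau)$ be a von Neumann algebra with a faithful normal tracial state (a {\em tracial
algebra}, for short), and write $\|x\|_1=\tau(|x|)$. For $x=(x_1,\dots,x_n)\in\M^n$ put
\begin{equation}\label{rad}
|||x|||=\E\,\Big\|\sum_{i=1}^n\eps_ix_i\Big\|_1~,
\end{equation}
the $\eps_i$ being independent random signs. We ask whether the $2^n$ terms in (\ref{rad}) can be
replaced, up to a constant factor, by $O(n)$ terms chosen once for all $x$.

If the vectors are given before the signs are drawn, this is possible in any normed space.
Bourgain, Lindenstrauss and Milman \cite{blm} proved that $Cn$ random sign vectors then serve
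simultaneously for all the multiples $(t_1x_1,\dots,t_nx_n)$, $t\in\R^n$. Friedland and Sodin
\cite{fs} reduced their number to $(1+\xi)n$, for any $\xi>0$. If $\M$ is commutative, the signs may
even be drawn first: one integrates Kashin's theorem \cite{k}, in its version for sign matrices
\cite{lprt,r}. The next theorem shows that this is lost in the noncommutative setting, whatever
orthonormal system is used in place of the signs. As usual, $\log^*n$ is the number of times that
the logarithm has to be applied to $n$ to reach a value $\le1$.

\begin{thm*}
There are universal constants $c,C>0$ with the following properties.
\begin{enumerate}
\item[(i)] Let $\varphi_1,\dots,\varphi_n$, $n\ge2$, be real or complex orthonormal functions on a
probability space $(J,\nu)$ with $N$ points. Then there exist a tracial algebra $\M$ and
$0\ne x\in\M^n$ such that
\[ \int_J\Big\|\sum_{i=1}^n\varphi_ix_i\Big\|_1d\nu
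    \le C\sqrt{\frac{\log(2N/n)}{\log^*n}}\;|||x|||~. \]
\item[(ii)] Let $C\le n\le N\le n^{1+c}$, and let $\eps_{ij}$, $i\le n$, $j\le N$, be independent
random signs. With probability at least $1-e^{-c\sqrt n}$ there exist a tracial algebra $\M$ and
$0\ne x\in\M^n$ such that
\[ \frac1N\sum_{j=1}^N\Big\|\sum_{i=1}^n\eps_{ij}x_i\Big\|_1\le n^{-c}\,|||x|||~. \]
\end{enumerate}
\end{thm*}

The norm (\ref{rad}) is described by the noncommutative Khinchin inequality of Lust-Piquard and
Pisier \cite{lp}, recalled below. Its proof by Haagerup and Musat \cite{hm} uses only moments of
order at most four, so $O(n^2)$ points are enough. The question whether a linear number of points
is enough, as in Kashin's theorem, is due to Pisier as far as we know; see \cite{p}. We are not
aware of any earlier superlinear lower bound.

The Theorem answers the question in the negative for general noncommutative $L_1$ spaces. It does
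not settle the version in which the $x_i$ must be matrices, since we do not know whether our
algebras embed in a tracial ultraproduct of matrix algebras. If they do, the $x_i$ in (i) and (ii)
can be replaced by matrices at the cost of a factor $2$, because both sides involve only finitely
many $L_1$ norms. Thus a positive answer for matrices would turn the algebras of Section~3 into
counterexamples to the Connes embedding problem, which was first answered negatively in \cite{mip}.

The proof has two ingredients. The main one is the following existence result. It says that any
well-conditioned covariance matrix that is entrywise close to the identity is realized by sparse
operators, that is, by operators whose $L_1$ norm is much smaller than their $L_2$ norm. There is no
restriction on the dimension. For commuting operators such a statement would contradict Kashin's
theorem.

\begin{prop*}
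Let $K\ge12$, $\lambda=1/K$, and let $G$ be a real symmetric $N\times N$ matrix such that
\[ K^{-1}I\le I+G\le KI~,\qquad \max_{i,j}|G_{ij}|\le K^{-800}~. \]
Then there exist self-adjoint elements $z_1,\dots,z_N$ of a tracial algebra for which
\begin{gather}
\|z_i\|_1\le5\lambda~,\label{p1}\\
\big\|\,[\tau(z_iz_j)]_{i,j}-\lambda(I+G)\,\big\|\le\lambda^{12}~,\label{p2}\\
\big|\tau(z_az_bz_cz_d)-\lambda^2\delta_{ab}\delta_{cd}-\lambda^2\delta_{ad}\delta_{bc}
    -\lambda\mathbf 1_{a=b=c=d}\big|\le\lambda^{12}~.\label{p3}
\end{gather}
\end{prop*}

The closest earlier results that we know concern commutative pseudo-expectations, which are
positive only on squares of polynomials of limited degree. Mohanty, Raghavendra and Xu \cite{mrx}
and Kunisky \cite{ku} build these from incoherent covariance matrices; see \cite{gjjpr} for random
ones. We borrow from that subject the factorization along minimal vertex separators \cite{bhk}.
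Planar graphs are only exponentially many, and this will give positivity in all degrees. Traces
defined by planar diagrams appear in \cite{gm,gjs}, and our estimate for a single graph refines the
method of Mingo and Speicher \cite{ms}.

The second ingredient reduces an arbitrary subspace of $\R^N$ to the situation of the Proposition.
It is an entropy increment argument for matrix exponentials, in the spirit of Lee, Raghavendra and
Steurer \cite{lrs}.

\section{Proof of Theorem}

We assume the Proposition, which is proved in Section~3. The letters $c,C$ stand for universal
constants whose values may change. For a scalar matrix $A$, $\|A\|$ is the operator norm and
$\|A\|_\row=\max_i\sum_j|A_{ij}|$. The latter norm is submultiplicative, and it dominates the former
on symmetric matrices. Scalar matrices act on tuples of operators by $(Ax)_j=\sum_iA_{ji}x_i$. Set
\[ \|x\|_{R+C}=\inf\Big\{\big\|(\textstyle\sum a_ia_i^*)^{1/2}\big\|_1
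    +\big\|(\sum b_i^*b_i)^{1/2}\big\|_1\;\Big|\;x_i=a_i+b_i\Big\}~. \]
This norm does not change if every $x_i$ is replaced by $x_i^*$, and
$\|Ax\|_{R+C}\le\|A\|\,\|x\|_{R+C}$.

\begin{thm*}[Lust-Piquard--Pisier \cite{lp}; see also \cite{hm}]
In every tracial algebra, $c\,\|x\|_{R+C}\le|||x|||\le\|x\|_{R+C}$.
\end{thm*}

In Claims \ref{sparse} and \ref{scale}, $X\subset\R^N$ is a subspace of dimension $n$, $Q$ is the
orthogonal projection onto $X$, and $P=I-Q$. Fix $p=4000$. We say that $X$ is
{\em $(k,\delta)$-flat} if there are real symmetric matrices $V,G$ such that
\[ \|V\|_\row\le k~,\qquad k^{-1}I\le I+G\le kI~,\qquad\max_{i,j}|G_{ij}|\le k^{-p}~, \]
and the matrix $\Sigma=V(I+G)V$ satisfies
\[ \Tr\Sigma\ge N/k~,\qquad\Tr P\Sigma\le\delta\Tr\Sigma~. \]

\vskip 10pt \noindent \textbf{Flat subspaces:} These contain operator-valued vectors that are close
to sparse ones.

\begin{clm}\label{sparse}
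Let $X$ be $(k,\delta)$-flat, where $k\ge12$, $\delta\le1/4$ and $N\ge k^{11}$. Then there is a
nonzero tuple $y=(y_1,\dots,y_N)$ of self-adjoint elements of a tracial algebra such that $Qy=y$ and
\[ \sum_{j=1}^N\|y_j\|_1\le C\sqrt{(\delta+1/k)N}\;\|y\|_{R+C}~. \]
\end{clm}

\begin{proof}
Apply the Proposition with $K=k^5$, and put $v=Vz$, $y=Qv$, $w=Pv$, $\sigma=\Tr\Sigma$ and
$S=\sum y_j^2$. By (\ref{p2}), the covariance matrix of $v$ differs from $\lambda\Sigma$ by at most
$Nk^2\lambda^{12}\le\lambda\sigma/k$ in trace norm. Hence
\[ \sum\tau(w_j^2)\le(\delta+1/k)\lambda\sigma~,\qquad\tau(S)\ge\lambda\sigma/2~. \]
Since $y=v-w$, the bound (\ref{p1}) and the Cauchy--Schwarz inequality give
\begin{equation}\label{up}
\sum\|y_j\|_1\le5k\lambda N+\sqrt{(\delta+1/k)N\lambda\sigma}\le C\sqrt{(\delta+1/k)N\lambda\sigma}~.
\end{equation}

Next, let $T=V^2$. Then $S\le\sum v_j^2=\sum T_{ab}z_az_b$. Also $\sum|T_{ab}|\le k^2N$, so that
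$\Tr T=\sigma-\Tr TG\le2\sigma$. By (\ref{p3}),
\[ \tau(S^2)\le\lambda^2(\Tr T)^2+2\lambda k^4N+\lambda^{12}k^4N^2
    \le7\lambda^2\sigma^2\le28\,\tau(S)^2~. \]
We finish by truncation, as in \cite{hm}. Let $t=112\,\tau(S)$, let $q$ be the spectral projection
of $S$ on $[0,t]$, and let $a_j=qy_jq$. Then $\sum a_j^2\le t$, and therefore
\[ \sqrt t\,\|y\|_{R+C}\ge\sum\tau(a_jy_j)\ge\tau(S)-2\tau(S(1-q))
    \ge\tau(S)-2\tau(S^2)/t\ge\tau(S)/2~. \]
Thus $\|y\|_{R+C}\ge c\sqrt{\lambda\sigma}$, and the claim follows from (\ref{up}).
\end{proof}

\vskip 10pt \noindent \textbf{Arbitrary subspaces:} Every subspace is flat at some scale $k$, which
is bounded in terms of $N/n$ and $\delta$ alone.

\begin{clm}\label{scale}
Let $0<\delta<1$ and $h_0=\max(N/n,1/\delta,C)$. Then $X$ is $(k,4\delta)$-flat for some $k\ge h_0$
with
\[ \log^*k\le\log^*h_0+C\delta^{-1}\log(2N/n)~. \]
\end{clm}

\begin{proof}
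Starting from $Y_0=0$, we construct symmetric matrices $Y_\ell$ and numbers $h_\ell\ge h_0$ such that
\begin{equation}\label{inv}
\|Y_\ell\|_\row\le h_\ell~,\qquad\Tr QY_\ell\ge-\ell\delta n/8~,\qquad
\Tr e^{Y_\ell}\le Ne^{-\ell\delta/4}~.
\end{equation}
By Jensen's inequality, $\Tr e^{Y_\ell}\ge\Tr Qe^{Y_\ell}\ge ne^{-\ell\delta/8}$. So (\ref{inv})
forces $\ell\le8\delta^{-1}\log(N/n)$ and $\Tr e^{Y_\ell}\ge n^2/N$. It is therefore enough to show
that either $X$ is $(e^{10h_\ell},4\delta)$-flat, or the construction can be continued with
$h_{\ell+1}\le\exp\exp(Ch_\ell)$.

Omit the index $\ell$, and put
\[ V=e^{Y/2}~,\quad T=e^Y~,\quad t=\Tr T~,\quad A=VPV~,\quad k=e^{10h}~. \]
Then $\|V^{\pm1}\|_\row\le e^{h/2}$ and $N/h^3\le\delta t\le t\le N$. Let $\mathcal G$ be the compact
convex set of symmetric matrices $G$ such that $|G_{ij}|\le u_i+u_j$ for some $u_i\ge0$ with
$\sum u_i\le Nk^{-2p}$.

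Suppose first that some $G_0\in\mathcal G$ satisfies
\begin{equation}\label{primal}
0\le I+G_0\le\sqrt k\,I~,\qquad\Tr A(I+G_0)\le\delta t~.
\end{equation}
At most $2Nk^{-p}$ indices have $u_i>k^{-p}/2$. Replace the corresponding rows and columns of $G_0$
by zeros, multiply the result by $1-1/k$, and call it $G$. Then $|G_{ij}|\le k^{-p}$,
$k^{-1}I\le I+G\le kI$, and $\Tr|G-G_0|\le2N/\sqrt k$. For $\Sigma=V(I+G)V$ we obtain
\[ \Tr P\Sigma\le\delta t+2Ne^{-4h}\le2\delta t~,\qquad\Tr\Sigma\ge t-Ne^hk^{-p}\ge t/2\ge N/k~, \]
so $X$ is $(k,4\delta)$-flat.

Suppose now that (\ref{primal}) has no solution in $\mathcal G$. By the minimax theorem there is a
symmetric $W$ such that
\[ \Tr A\Gamma+\Tr W(I+G-\Gamma)>\delta t
    \quad\text{whenever }0\le\Gamma\le\sqrt k\,I\text{ and }G\in\mathcal G~. \]
Minimize over $\Gamma$, and over those $G$ that are supported on one row and the matching column.
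With $\beta=\Tr(W-A)_+$, this gives
\[ \delta t+\sqrt k\,\beta+Nk^{-2p}\|W\|_\row<\Tr W\le\Tr A+\beta\le N+\beta~. \]
Thus $\beta\le2N/\sqrt k$ and $\|W\|_\row\le k^{2p}$. The matrices $Z=V^{-1}WV^{-1}$ and
$E=V^{-1}(W-A)_+V^{-1}\ge0$ therefore satisfy
\begin{equation}\label{dual}
Z\le P+E~,\quad\Tr E\le2Ne^{-4h}~,\quad\Tr TZ>\delta t~,\quad\|Z\|_\row\le b:=k^{2p+1}~.
\end{equation}

Let $\psi(s)=\log(1-\frac12\min(s,1))$. Since $\Tr(Z-I)_+\le\Tr E$,
\begin{equation}\label{gain}
\Tr Te^{\psi(Z)}=t-\tfrac12\Tr TZ+\tfrac12\Tr T(Z-I)_+\le(1-\delta/2)t+Ne^{-3h}~.
\end{equation}
To bound $\Tr Q\psi(Z)$ from below, let $\phi(s)=(1-\min(s,\frac12))^{-1}\in(0,2]$ and
$B=\phi(Z)Q$. As $PB=P(B-Q)$, (\ref{dual}) yields
\[ \Tr B^*ZB\le\Tr(B-Q)^*(B-Q)+4\Tr E~. \]
In other words, $\Tr Qf(Z)\ge-4\Tr E$, where $f(s)=(\phi(s)-1)^2-s\phi(s)^2$. For $s\le1/2$ we have
$f(s)=-s/(1-s)\le\log(1-s)\le2\psi(s)$. For $s\ge1/2$ we have $f(s)=1-4s$, and the inequality
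$f\le2\psi$ persists because $\psi$ is $1$-Lipschitz. Hence
\begin{equation}\label{loss}
\Tr Q\psi(Z)\ge-4Ne^{-4h}~.
\end{equation}

Let $q$ be the Bernstein polynomial of $\psi$ on $[-b,b]$ of degree $r=\lceil b^2k^2\rceil$. Then
$|q-\psi|\le1/k$ on this interval, and $\|q(Z)\|_\row\le b2^r\le\exp\exp(Ch)$. Put
$Y_{\ell+1}=Y+q(Z)$. By (\ref{loss}), $\Tr Qq(Z)\ge-\delta n/8$. By (\ref{gain}) and the
Golden--Thompson inequality,
\[ \Tr e^{Y+q(Z)}\le\Tr e^Ye^{q(Z)}\le e^{1/k}\big((1-\delta/2)t+Ne^{-3h}\big)\le e^{-\delta/4}t~. \]
This proves (\ref{inv}) for $\ell+1$.
\end{proof}

We can now prove (i). Let $\delta=C_1\log(2N/n)/\log^*n$, where $C_1$ is a large constant. We may
assume that $\delta\le1/16$, since otherwise $x=(1,0,\dots,0)$ will do. In particular, $\log^*n$ is
large.

For each point $j\in J$ of positive mass $\nu_j$, take $m_j=\lceil N\nu_j\rceil$ copies of the row
$(\varphi_i(j)\nu_j/m_j)_{i\le n}$. These rows form a matrix $\Psi$ of rank $n$ with $N_1\le2N$ rows,
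and
\[ \|\Psi\|\le N^{-1/2}~,\qquad
    \sum_l\|(\Psi x)_l\|_1=\int_J\Big\|\sum\varphi_ix_i\Big\|_1d\nu~. \]
View $\Psi(\mathbb C^n)$ as a real subspace $X\subset\R^{2N_1}$ of dimension $2n$. If $C_1$ is large
enough, Claim~\ref{scale} shows that $X$ is $(k,4\delta)$-flat with $k\ge1/\delta$ and
$\log^*k\le\frac12\log^*n$, so that $k^{11}\le n$. Take $y$ from Claim~\ref{sparse}. The tuple
$(y_l+\mathrm iy_{N_1+l})_{l\le N_1}$ equals $\Psi x$ for some $x\ne0$, and
$\|y\|_{R+C}\le2\|\Psi x\|_{R+C}\le2N^{-1/2}\|x\|_{R+C}$. Therefore
\[ \sum_l\|(\Psi x)_l\|_1\le\sum_j\|y_j\|_1\le C\sqrt\delta\,\|x\|_{R+C}\le C\sqrt\delta\,|||x|||~. \]

\vskip 10pt \noindent \textbf{Random signs:} Here no iteration is needed. Let $\alpha=10^{-5}$, let
$n$ be large, and let $n\le N\le n^{1+\alpha}$. Let $A$ be the $N\times n$ matrix whose rows are the
unit vectors $a_j=(\eps_{ij}/\sqrt n)_{i\le n}$, and let $X$ be its range. The matrix
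$F=A(I+A^*A)^{-1}A^*$ satisfies $0\le F\le I$ and $PF=0$. If $B_j=I+\sum_{l\ne j}a_la_l^*$, then
\[ F_{jl}=\frac{\langle a_j,B_j^{-1}a_l\rangle}{1+\langle a_j,B_j^{-1}a_j\rangle}~. \]
For $l\ne j$ the vector $B_j^{-1}a_l$ has length at most $1$ and is independent of $a_j$. By
Hoeffding's inequality and the standard bound for the norm of a sign matrix, with probability at
least $1-e^{-c\sqrt n}$,
\[ \max_{j\ne l}|F_{jl}|\le n^{-1/4}~,\qquad\|A\|^2\le CN/n~. \]
On this event $\Tr F\ge N/(1+\|A\|^2)\ge cn$. Put $\gamma=n^{-4\alpha}$ and
\[ V=\operatorname{diag}(F_{jj}+\gamma)^{1/2}~,\qquad I+G=V^{-1}(F+\gamma I)V^{-1}~. \]
Then $G$ has zero diagonal, $|G_{jl}|\le n^{-1/4}/\gamma$, and $\Sigma=F+\gamma I$. So $X$ is
$(2/\gamma,Cn^{-3\alpha})$-flat. Write the tuple given by Claim~\ref{sparse} as $y=\sqrt n\,Ax$. Then
\[ \frac1N\sum_j\Big\|\sum_i\eps_{ij}x_i\Big\|_1\le Cn^{-3\alpha/2}N^{-1/2}\|y\|_{R+C}
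    \le Cn^{-3\alpha/2}\,|||x|||~, \]
which proves (ii). $\hfill\square$

\section{Proof of Proposition}

The notation of Section~2 is no longer in force. Let $\Omega=\{1,\dots,N\}\times\{-1,1\}$, and let
$\mu$ give mass $\lambda/2$ to each point of $\Omega$. Define
\[ g\big((i,s),(j,s')\big)=ss'G_{ij}/\lambda~,\qquad e_i(j,s)=s\,\delta_{ij}~. \]
The functions $e_i/\sqrt\lambda$ are orthonormal in $L_2(\mu)$. The integral operator with kernel $g$
acts on their span by the matrix $G$, and vanishes on its orthogonal complement. Hence
\begin{equation}\label{gpos}
I+g\ge K^{-1}I\quad\text{on }L_2(\mu)~.
\end{equation}
The trace will be a sum over planar graphs, with a variable in $\Omega$ at each vertex and a factor
$g$ on each edge. Put $\theta=K^{-20}$.

\vskip 10pt \noindent \textbf{A bound for one graph:} A finite simple graph $H=(V,E)$ with a set
$R\subset V$ of {\em roots} is called {\em admissible} if
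\begin{enumerate}
\item[(a)] every vertex outside $R$ has degree at least $3$;
\item[(b)] every nonempty set $W\subset V\setminus R$ has at least two neighbours outside $W$.
\end{enumerate}
For $R=A\cup B$, where $A$ and $B$ may intersect, define $T_H:L_2(\mu^B)\to L_2(\mu^A)$ by
\[ \langle\phi,T_H\psi\rangle
    =\int_{\Omega^V}\phi(\omega_A)\,\psi(\omega_B)\prod_{uv\in E}g(\omega_u,\omega_v)\,d\mu^V~. \]
Below, disjoint paths are vertex-disjoint, and a path may consist of one vertex. A {\em wire} is a
component of $H$ that consists of a single edge from $A\setminus B$ to $B\setminus A$.

\begin{clm}\label{norm}
Let $H$ be admissible with roots $A\cup B$. Suppose that $|A|=|B|=r$, that there are $r$ disjoint
paths from $A$ to $B$, and that $H$ has no wires. Then $\|T_H\|\le\theta^{|E|}$.
\end{clm}

\begin{proof}
If a non-root has odd degree, summation over its sign shows that $T_H=0$. So assume that all
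non-roots have degree at least $4$. The matrix $h=g/(2K^2)$ has norm at most $1$ on $\ell_2(\Omega)$,
and its entries are bounded by $\eta=K^{-800}$. Define $T'_H$ like $T_H$, with $h$ in place of $g$
and the counting measure in place of $\mu$. Since $|V|\ge r$, we have
$\|T_H\|\le(2K^2)^{|E|}\|T'_H\|$. It suffices to prove that
\begin{equation}\label{goal}
\|T'_H\|\le\eta^{|E|/33}~.
\end{equation}

Each of the $r$ paths meets $A$ only at its first vertex and $B$ only at its last one. An edge with
both ends in $A$ thus lies on none of them, and it multiplies $\phi$ by a function bounded by $\eta$.
Deleting this edge creates at most two wires. These can be deleted too, since a wire is a tensor
factor of norm at most $1$. We gain a factor $\eta$ for at most three edges, so in proving
(\ref{goal}) we may assume that there are no edges inside $A$.

{\em An ordering.} We order $V$ so that each vertex outside $A$ has an earlier neighbour and each
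vertex outside $B$ has a later one. First list the $r$ paths, one after another. If some vertices
remain, let $W$ be a component of the graph that they induce. By (b), $W$ has two listed neighbours
$u<u'$. Take a path from $u$ to $u'$ whose interior is nonempty and lies in $W$, insert this interior
immediately after $u$, and repeat. Finally, move the leaves (vertices of degree one) that lie in
$B\setminus A$ to the very end; this preserves the required property. For $u\notin B$ let $\pi(u)$ be
the last neighbour of $u$, and let $m(v)=|\pi^{-1}(v)|$.

{\em A product of contractions.} We transform $\phi(\omega_A)$ into $(T'_H)^*\phi$ by visiting the
vertices in order. The variables in $A$ are present from the start. Any other variable $\omega_v$
appears during the visit to $v$, and $\omega_u$, $u\notin B$, is summed out during the visit to
$\pi(u)$. At $v$ we do the following.
\begin{itemize}
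\item If $m(v)\ge1$, multiply by $\prod_{\pi(u)=v}h(\omega_u,\omega_v)$ and sum over these
$\omega_u$. This applies $h$ in each of these variables and then restricts to a diagonal, so it is a
contraction in $\ell_2$.
\item If $m(v)=0$ and $v\notin A$, multiply by $h(\omega_u,\omega_v)$ for one earlier neighbour $u$.
This introduces $\omega_v$, and is a contraction because the rows of $h$ have length at most $1$.
\item Multiply by $h(\omega_u,\omega_v)$ for every remaining earlier neighbour $u$. Both variables
are present, so each such multiplication has norm at most $\eta$.
\end{itemize}
Hence $\|T'_H\|\le\eta^d$, where the number of edges of the third kind is
\[ d=\sum_v\chi(v)~,\qquad
    \chi(v)=\tfrac12\deg v-\mathbf 1_{v\notin B}-\mathbf 1_{v\notin A,\ m(v)=0}~. \]
With $q=|V|-r$, it follows that $|E|\le d+2q$. To prove (\ref{goal}) we show that $d\ge q/16$.

{\em Counting.} Since the paths are disjoint, a vertex is adjacent to at most one leaf in
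$A\setminus B$, and to at most one leaf in $B\setminus A$. A leaf $a\in A\setminus B$ has $m(a)=0$
and $\chi(a)=-1/2$. Transfer $1/2$ to it from its neighbour $\pi(a)\notin A$, and denote the new
weights by $\chi'$. Only vertices $v\notin A$ with $m(v)\ge1$ pay, and they pay at most once.

Call $v$ exceptional if $v\in A\setminus B$ and $\deg v=2$. Then $\chi'(v)=0$, and $m(v)\le1$
because $v$ has a later neighbour. Every other vertex satisfies $\chi'(v)\ge m(v)/8$, as follows.
\begin{itemize}
\item A leaf in $A\setminus B$ has $\chi'=m=0$. A vertex of $A\setminus B$ of degree at least $3$ has
$\chi'=\frac12\deg v-1\ge\frac16\deg v$. A vertex of $A\cap B$ has $\chi'=\frac12\deg v$.
\item A non-root has $\chi'=\frac12\deg v-2\ge0$ if $m=0$, and otherwise
$\chi'\ge\frac12(\deg v-3)\ge\frac18\deg v$.
\item A vertex of $B\setminus A$ of degree at least $2$ has $\chi'\ge0$ if $m=0$, and otherwise
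$\chi'\ge\frac12(\deg v-1)\ge\frac14\deg v$.
\item The neighbour $u$ of a leaf $v\in B\setminus A$ is outside $B$, and $\pi(u)=v$ by the choice of
the order. So $m(v)=1$. As there are no wires, $v$ does not pay, and $\chi'(v)=1/2$.
\end{itemize}
At most $|A\setminus B|$ vertices $u$ have exceptional $\pi(u)$. At least $|A\setminus B|$ vertices,
namely those of $A\setminus B$, have non-exceptional $\pi(u)$. So the sum of $m(v)$ over the
non-exceptional vertices is at least $q/2$, whence $d\ge q/16$.
\end{proof}

If $A=B=R$, then $T_H$ is a multiplication operator. Thus every admissible graph satisfies
\begin{equation}\label{point}
\Big|\int\prod_{uv\in E}g(\omega_u,\omega_v)\,d\mu^{V\setminus R}\Big|\le\theta^{|E|}
\qquad\text{for all }\omega_R~.
\end{equation}

\vskip 10pt \noindent \textbf{The trace:} A {\em diagram} with $\ell$ legs is a simple graph drawn
without crossings inside a disc, together with $\ell$ non-crossing arcs, the {\em legs}, that join
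$\ell$ marked boundary points to vertices $v_1,\dots,v_\ell$. The marked points are numbered
clockwise, and the $v_m$ need not be distinct. We require the graph to be admissible with roots
$\{v_1,\dots,v_\ell\}$; legs do not count as edges. Diagrams are identified up to homeomorphisms that
fix the boundary.

By (b), every component contains a root. Collapsing the boundary to a point therefore gives a
connected rooted planar map, which determines the diagram. By Tutte's formula \cite{t}, the number
of rooted planar maps with $m$ edges is $2\cdot3^m(2m)!/(m!\,(m+2)!)\le12^m$. Hence
\begin{equation}\label{count}
\#\{\text{diagrams with $\ell$ legs and $e$ edges}\}\le12^{\ell+e}~.
\end{equation}
On polynomials in noncommuting self-adjoint variables $z_1,\dots,z_N$, define a linear functional by
\begin{equation}\label{trace}
\tau(z_{i_1}\cdots z_{i_\ell})=\sum_{\text{diagrams}}\ \int_{\Omega^V}
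    \prod_{m=1}^\ell e_{i_m}(\omega_{v_m})\prod_{uv\in E}g(\omega_u,\omega_v)\,d\mu^V~.
\end{equation}
By (\ref{point}), a term with $e$ edges is at most $\theta^e$ in absolute value. So the series
converges absolutely, and its sum is bounded by $2\cdot12^\ell$. We have $\tau(1)=1$. Rotating and
reflecting the disc shows that $\tau$ is tracial and Hermitian. The issue is positivity.

\vskip 10pt \noindent \textbf{Cutting a diagram:} Let $f,f'$ be monomials. Draw the diagrams for
$\tau(f^*f')$ in a rectangle, with the letters of $f$ on the left side and those of $f'$ on the right
side, both read downwards. Let $A$ and $B$ be the sets of endpoints of the left and of the right
legs.

A {\em separation} is a pair $(Y,Z)$ with $A\subset Y$, $B\subset Z$, $Y\cup Z=V$, and no edges
between $Y\setminus Z$ and $Z\setminus Y$. Its {\em order} is $|Y\cap Z|$. By Menger's theorem, the
minimal order equals the maximal number of disjoint paths from $A$ to $B$. If $(Y,Z)$ and $(Y',Z')$
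are separations, so are $(Y\cap Y',Z\cup Z')$ and $(Y\cup Y',Z\cap Z')$, with the same sum of orders.
Hence among the separations of minimal order there is a {\em leftmost} one, for which $Y$ is
smallest and $Z$ is largest. We single out three kinds of diagrams.
\begin{itemize}
\item A diagram is a {\em cap} if its right legs end at distinct, pairwise non-adjacent vertices,
and $(V,B)$ is its only separation of order at most $|B|$.
\item It is {\em linked} if its left legs end at distinct vertices, and there are $|A|$ disjoint
paths from $A$ to $B$.
\item It is {\em tight} if both it and its mirror image are linked.
\end{itemize}
To {\em glue} a cap with $r$ right legs to a linked diagram with $r$ left legs, put them side by side
and contract each of the $r$ joined legs to a vertex.

\begin{clm}\label{cut}
Gluing is a bijection from such pairs, with $r=0,1,2,\dots$, onto the set of all diagrams in the
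rectangle. The number $r$ is the minimal order of a separation of the glued diagram.
\end{clm}

\begin{proof}
{\em Gluing gives a diagram.} Let $Y$ and $Z$ be the vertex sets of the cap and of the linked
diagram, let $U=Y\cap Z$, and let $A,B$ refer to the glued graph. This graph is simple, since the cap
has no edges inside $U$. Menger's theorem gives $r$ disjoint paths across the cap, and they extend to
$r$ disjoint paths from $A$ to $B$, one through each vertex of $U$.

Condition (a) needs checking only at $u\in U\setminus(A\cup B)$. Let $D$ be the set of neighbours of
$u$ in the cap. If $|D|\le1$, then $(Y\setminus\{u\},U\cup D)$ is a second separation of the cap of
order at most $r$. So $|D|\ge2$, and the path from $u$ to $B$ supplies a third neighbour. For (b), let
$W$ be a nonempty set of non-roots. If $W$ meets $U$, one of the paths enters and leaves $W$ through
two distinct vertices. Otherwise, apply (b) within one of the two pieces that $W$ meets.

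The separation $(Y,Z)$ has the minimal order $r$. If $(Y',Z')$ is the leftmost one, then
$(Y',Z'\cap Y)$ is a separation of the cap of order $r$. Therefore $(Y',Z')=(Y,Z)$.

{\em Every diagram can be cut.} Let $(Y,Z)$ be the leftmost separation of minimal order $r$, and let
$U=Y\cap Z$. Fix $r$ disjoint paths from $A$ to $B$. Each meets $U$ once, and stays in $Z$ from then
on. Let $H_1$ be the graph induced on $Y$ with the edges inside $U$ deleted, and let $H_2$ be the
graph induced on $Z$. They are admissible with roots $A\cup U$ and $U\cup B$ respectively, since their
non-roots keep all their edges. The graph $H_2$ contains $r$ disjoint paths from $U$ to $B$. If
$(Y',Z')$ separates $A$ from $U$ in $H_1$ and has order at most $r$, then $(Y',Z'\cup Z)$ is a
separation of the whole graph of the same order. This forces $Y'=Y$ and $Z'=U$. Thus $H_1$ and $H_2$
have the properties required of a cap and of a linked diagram, and it remains to cut the drawing.

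Let $\mathcal L$ be the union of the left side, the left legs and $H_1$, with the points of $U$
removed. Let $\mathcal R$ be the union of the right side, the right legs and $H_2$. The set
$\mathcal L$ is connected, for a component of $Y\setminus U$ that misses $A$ could be moved from $Y$
to $Z$. The set $\mathcal R$ is connected as well. Indeed, a component of $H_2$ that meets $U$
contains a path to $B$, and any other component contains a root, which must lie in $B$.

At each $u\in U$ there are edges or legs of both $\mathcal L$ and $\mathcal R$. We show that those of
$\mathcal L$ are consecutive in the cyclic order at $u$. If they are not, there is a simple closed
curve in $\mathcal L\cup\{u\}$ into whose interior $\mathcal R$ enters from $u$. The right side is
outside this curve, and $\mathcal R$ meets the curve only at $u$. Hence the set $W$ of vertices of
$Z$ inside the curve is nonempty and misses $B$. It also misses $U$, because the paths from
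$U\setminus\{u\}$ to $B$ avoid $u$. So $W$ consists of non-roots, and $u$ is its only outside
neighbour. This contradicts (b).

We can therefore pull each $u\in U$ apart into a left and a right vertex, joined by a new arc. The
drawing now consists of two disjoint connected sets, containing the two vertical sides, and $r$ arcs
between them. The right set lies in a single face of the left set. The boundary of a thin
neighbourhood of the left set, within this face, runs from the top of the rectangle to its bottom. It
crosses each new arc once and meets nothing else. Cutting along it produces a cap and a linked
diagram whose gluing is the given diagram.

Finally, if the diagram was obtained by gluing, the leftmost separation recovers the two graphs, as
we saw above, and pulling apart undoes the contraction. So the pair is unique.
\end{proof}

\vskip 10pt \noindent \textbf{Positivity:} Apply the mirror image of Claim~\ref{cut} to a linked
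diagram with $r$ left legs. Its minimal order of separation is $r$, so it splits into a tight diagram
with $r$ legs on each side and a mirrored cap. Conversely, such a pair glues to a linked diagram.
Thus diagrams correspond bijectively to triples consisting of a cap, a tight diagram and a mirrored
cap.

For a monomial $f$, let $\Phi_rf\in L_2(\mu)^{\otimes r}$ be the sum, over all caps with $r$ right
legs and with $f$ written on the left legs, of the integrals in (\ref{trace}), where the $r$ variables
at the right legs are kept fixed. This sum converges absolutely by (\ref{point}) and (\ref{count}),
and it is empty for $r>\deg f$. Extend $\Phi_r$ by linearity. Let $M_r=\sum T_H$, summed over the
tight diagrams with $r$ legs on each side; in particular $M_0=1$. Then, for real polynomials,
\begin{equation}\label{fact}
\tau(f^*f')=\sum_{r\ge0}\langle\Phi_rf,\,M_r\Phi_rf'\rangle~,
\end{equation}
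provided that the series for $M_r$ converges absolutely. We now check this, and show that $M_r\ge0$.

Each component of a tight diagram joins the left side to the right side, and has equally many legs on
the two sides. By planarity, the components are stacked one above another. If $C_j$ is the sum of
$T_H$ over the connected tight diagrams with $j$ legs on each side, it follows that
\begin{equation}\label{rec}
M_r=\sum_{j=1}^rC_j\otimes M_{r-j}~.
\end{equation}
The single vertex and the wire contribute $I+g$ to $C_1$. Put $C_1'=C_1-I-g$, and $C_j'=C_j$ for
$j\ge2$. These operators are self-adjoint, by reflection. A diagram that contributes to $C'_j$ has
$e\ge\max(1,j-1)$ edges, and Claim~\ref{norm} applies to it. Together with (\ref{count}), this gives
absolute convergence and the bound
\begin{equation}\label{small}
\sum_{j\ge1}(2K)^{j-1}\|C_j'\|\le\sum_{e\ge1}2e\,(2K\cdot12^5\,\theta)^e\le K^{-13}~.
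\end{equation}
We prove by induction on $r$ that
\[ M_r\ge(2K)^{-1}I\otimes M_{r-1}\ge0~. \]
The previous cases give $0\le I^{\otimes j}\otimes M_{r-j}\le(2K)^{j-1}I\otimes M_{r-1}$ for
$1\le j\le r$. So (\ref{gpos}), (\ref{rec}) and (\ref{small}) yield
$M_r\ge(K^{-1}-K^{-13})\,I\otimes M_{r-1}$, as required. By (\ref{fact}), $\tau(f^*f)\ge0$ for all
real, and hence for all complex, polynomials $f$.

Since words of length $\ell$ have trace at most $2\cdot12^\ell$, repeated use of the Cauchy--Schwarz
inequality gives $\tau(f^*z_i^2f)\le144\,\tau(f^*f)$. So the $z_i$ act as bounded self-adjoint
operators in the GNS representation of $\tau$. They generate a von Neumann algebra $\M$, on which
$\tau$ is a faithful normal tracial state.

\vskip 10pt \noindent \textbf{Moments:} A connected diagram with one leg on each side is tight. By
(b), a disconnected one consists of two isolated vertices, and it contributes
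$\int e_i\,d\mu\int e_j\,d\mu=0$. Hence $\tau(z_iz_j)=\langle e_i,C_1e_j\rangle$, and (\ref{p2})
follows from (\ref{small}).

For a word of length at most $6$, the diagrams with at least one edge contribute at most
$\sum_{e\ge1}12^{6+e}\theta^e\le\lambda^{12}$ in absolute value. The diagrams without edges are the
non-crossing partitions of the legs. A block contributes the factor $\lambda$ if it has even size and
all its letters are equal, and $0$ otherwise. This proves (\ref{p3}). It also shows that, up to errors
of at most $\lambda^{12}$, the moments $\tau(z_i^2)$, $\tau(z_i^4)$ and $\tau(z_i^6)$ equal
\[ \lambda~,\qquad\lambda+2\lambda^2~,\qquad\lambda+6\lambda^2+5\lambda^3~. \]
Thus $\tau(z_i^2)\le2\lambda$ and $\tau((z_i-z_i^3)^2)\le9\lambda^2$. Since $|s|\le s^2+|s-s^3|$ for
all real $s$, we obtain $\|z_i\|_1\le5\lambda$, which is (\ref{p1}). $\hfill\square$

\end{document}
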